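\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\mG}{{\mathsf G}}
\newcommand{\mH}{{\mathsf H}}
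\newcommand{\mI}{{\mathsf I}}
\newcommand{\mL}{{\mathsf L}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\prim}{{\mathrm{prim}}}
\newcommand{\vTev}{{\mathrm{vTev}}}
\newcommand{\br}[1]{\langle #1 \rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Birational minimality of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $X$ be a nonsingular complex hypersurface of degree and dimension at
  least 3 which has odd dimension or, more generally, has no primitive Hodge
  classes. We prove that the cohomology of $X$ embeds, by an algebraic
  correspondence, in the cohomology of every nonsingular projective variety
  birational to $X$. No relation between degree and dimension is assumed. The
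  degree and the rational Hodge structure are therefore birational invariants
  of such hypersurfaces, and a generic birational Torelli theorem follows. The
  starting point is the factor $((e-1)!)^n$ in the formula of Buch and
  Pandharipande for the Tevelev degrees of a hypersurface of degree $e$. Modulo
  a prime dividing $e-1$, the quantum differential equation has a quotient of
  rank one, and we show that the quotient survives arbitrary algebraic
  incidence conditions.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Birational models}

Let $X\subset\bP^{r+1}$ be a nonsingular hypersurface over $\C$ of degree
$e\geq 3$ and dimension $r\geq 3$. The cohomology of $X$ is spanned by the
powers of the hyperplane class $\mH$ and by the primitive cohomology, which has
rank
\begin{equation}\label{eqn:rank}
  \dim H^r_\prim(X,\Q)=\frac{(e-1)^{r+2}+(-1)^r(e-1)}{e}\,.
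\end{equation}
Blowing up $X$ enlarges the cohomology. Our subject is whether a later sequence
of blow-downs can remove any of the original part.

\begin{defn}
  The hypersurface $X$ is \textbf{Hodge general} if $H^r_\prim(X,\Q)$ contains
  no non-zero Hodge class.
\end{defn}

If $r$ is odd, \emph{every} nonsingular $X$ is Hodge general. If $r$ is even, a
very general $X$ is Hodge general by the Noether-Lefschetz theorem.

\begin{thm}\label{thm:main}
  Let $X$ be a Hodge general hypersurface of degree $e\geq3$ and dimension
  $r\geq3$, and let $Y$ be a nonsingular projective variety birational to $X$.
  Then, there is an algebraic cycle\footnote{The cycle has $\Q$-coefficients
  and may have components of different dimensions.} $Z$ on $X\times Y$ for
  which
  \[
    Z_*:H^*(X,\Q)\to H^*(Y,\Q)
  \]
  is injective.
\end{thm}

\begin{cor}\label{cor:betti}
  With $X$ and $Y$ as in Theorem~\ref{thm:main}, we have for every $k\in\Z$
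  \[
    \sum_{i-j=k}h^{i,j}(X)\ \leq\ \sum_{i-j=k}h^{i,j}(Y)\,.
  \]
  In particular, $X$ has the least total Betti number in its birational class.
\end{cor}

The case $Y=\bP^r$ says that $X$ is not rational. Some hypothesis is needed in
even dimension, since a cubic containing two disjoint linear spaces of dimension
$r/2$ is rational. Nor can birational equivalence be weakened to stable
birational equivalence: Tschinkel and Zhang \cite{TZ} have found stably rational
nonsingular cubics in every dimension $r\geq3$.

\subsection{Birational classification}

Theorem~\ref{thm:main} can be applied in both directions when $Y$ is also a
hypersurface.

\begin{cor}\label{cor:invariant}
  Let $X$ and $X'$ be birational Hodge general hypersurfaces of degrees and
  dimension at least 3. Then, $X$ and $X'$ have the same degree, and an
  algebraic correspondence induces an isomorphism of Hodge structures
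  \[
    H^r_\prim(X,\Q)\cong H^r_\prim(X',\Q)\,.
  \]
  Up to isomorphism, a birational class contains at most countably many such
  hypersurfaces.
\end{cor}

\begin{cor}\label{cor:torelli}
  For all but finitely many pairs $(e,r)$ with $e,r\geq3$, a very general
  hypersurface of degree $e$ and dimension $r$ is isomorphic to every
  nonsingular hypersurface of degree $e$ birational to it. The statement holds
  for cubics whenever $3$ does not divide $r+2$.
\end{cor}

Earlier results on the birational type of a Fano hypersurface are of three
kinds.

\vspace{6pt}
\noindent $\bullet$ When $e$ is close to $r$, the method of maximal
singularities shows that birational maps between hypersurfaces are isomorphisms.
See \cite{IM,dF} for $e=r+1$ and \cite{Puk} for general hypersurfaces of large
dimension with $e=r$.

\vspace{6pt}
\noindent $\bullet$ Clemens and Griffiths \cite{CG} proved that the intermediate
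Jacobian of a cubic threefold cannot come from the centers of blow-ups.
Theorem~\ref{thm:main} is an analogue of their result in all degrees and
dimensions. The closest work in higher dimension is the theory of Hodge atoms of
Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY}, where quantum cohomology is
used to prove that very general cubic fourfolds are irrational; see also
\cite{Gue,CCKKM}. These arguments compare $X$ with all varieties of dimension at
most $r-2$. We make no such comparison, and we do not use weak factorization.

\vspace{6pt}
\noindent $\bullet$ By degeneration, very general hypersurfaces of degree at
least 4 are not stably rational \cite{Hot,BBPZ}, so two very general ones of the
same degree are not stably birational \cite{Shi}. Voisin \cite{Voi26} has proved
a stable birational Torelli theorem for very general cubic threefolds.

\vspace{6pt}
These results do not reach an arbitrary nonsingular hypersurface of large odd
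dimension and small degree, or cubics of dimension at least 5. We do not decide
whether the hypersurfaces of Corollary~\ref{cor:invariant} are always
isomorphic. See \cite{Kol} for a survey of that problem.

\subsection{Tevelev degrees modulo $p$}

For $r\geq 2e-3$ and $g+n\geq2$, Buch and Pandharipande \cite[Thm.~1.5]{BP}
found that the virtual number of maps of degree $d$ from a fixed $n$-pointed
curve of genus $g$ through $n$ general points of $X$ is
\[
  \vTev^X_{g,d,n}=((e-1)!)^n\,(r+2-e)^g\,e^{(d-n)e-g+1}
\]
when the dimensions match. Each point condition contributes a factor of every
prime $p<e$ with $p\nmid e$. The factor $(e-1)!$ also divides the constant term
of the quantum differential equation of $X$, so the equation has a constant
solution modulo $p$.

A birational map imposes incidence conditions of unbounded complexity on the
curves in $X$. The proof of Theorem~\ref{thm:main} has three steps.

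\begin{enumerate}
  \item[(i)] The solution modulo $p$ survives all algebraic incidence conditions
    (Theorem~\ref{thm:flat}). Here, we use that $X$ is Hodge general.
  \item[(ii)] The curve classes which occur in the deformed solution obey the
    inequalities satisfied by curves through a general point
    (Theorem~\ref{thm:support}).
  \item[(iii)] The inequalities allow rational equivalences on the arc space of
    $Y$ to be used in calculations on $X$ (Section~\ref{sec:birational}).
\end{enumerate}

Virtual classes of stable maps have denominators, so we work with cycles in
spaces of jets instead. No result of Gromov-Witten theory enters the proofs.

Several ideas are borrowed. Section~\ref{sec:qde} follows the loop space picture
of Givental \cite{Giv} and Iritani \cite{Iri}, together with the dimensional
reduction of \cite{KS}. The induction in Proposition~\ref{prop:linear} is a
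topological form of the arguments for factorizable systems in \cite{KS,Oko}.
Step (ii) is suggested by the relation between $p$-curvature and quantum
Steenrod operations, for which see \cite{PS}. Newton's method is used in
Lemma~\ref{lemma:Y} as in \cite{Dri}.


\section{The quantum differential equation}\label{sec:qde}

\subsection{Notation}

Let $X$ be as in Theorem~\ref{thm:main}, with equation $F$ and affine cone
$\wh X\subset\C^{r+2}$. Fix a prime $p<e$ which does not divide $e$, for example
a prime factor of $e-1$. Homology and cohomology have coefficients in
$R=\Z_{(p)}$. Since $p\nmid e$,
\[
  H^*(X)=R[\mH]/(\mH^{r+1})\oplus V\,,
\]
where the primitive part $V$ is free and has a perfect intersection form.

Let $\cD$ be the $R[z]$-algebra with generators $q,h$ and relation $hq=q(h+z)$.
It acts on
\[
  \cO=\cD/\cD h=R[q,z]
\]
with $h=zq\,\partial_q$. We write $(x)_m=x(x-z)\cdots(x-(m-1)z)$ and set
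\[
  \mL=h^{r+1}-e\,(eh-z)_{e-1}\,q\ \in\cD\,.
\]
In the module $\cO$, we have
\begin{equation}\label{eqn:modp}
  \mL\cdot1=-e!\,z^{e-1}q\ \equiv\ 0 \mod p\,.
\end{equation}

\subsection{Jets}

For a monic polynomial $D\in\C[t]$, consider the vector space of pairs
\[
  f\in(\C[t]/D)^{r+2}\,,\ \ \ \ P\in D^{-1}\C[t]/\C[t]\,.
\]
Let $W$ be the sum of the residues of $P\,F(f)\,dt$ at the roots of $D$, and let
$\cH(D)$ be the closed subset $\operatorname{Re}W\geq0$. The same definition is
used for families of polynomials $D$.

The torus $T=(\C^*)^2$ acts by scaling $f$ and \emph{rotating} $t$. It acts on
$P$ so that $W$ is invariant. The \emph{weight} of an eigenfunction is the
equivariant class of its divisor. We choose generators $h,z$ of
$H^2_T(\mathrm{pt})$ such that $t$ has weight $z$ and the coefficient of $t^j$
in $f$ has weight $h-jz$. Equivariant Borel-Moore homology is denoted by
$H^T_*$.

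If $D$ divides $D'$, a chain in $\cH(D)$ determines a chain in $\cH(D')$ by
pull-back in $f$ and inclusion in $P$. We call the operation
\emph{stabilization} and suppress it from the notation. Let
\[
  A=\varinjlim_L H^T_*(\cH(t^L))\,,
\]
and let $\one\in A$ be the class of $\{P=0\}$. Sending a chain $c$ to
$(-1)^e\{(tf,P)\mid(f,t^eP)\in c\}$ defines an operator $q$ which makes $A$ a
$\cD$-module.

Let $C$ be a variety of jets $f$, taken modulo a multiple of $D$, on which $D$
divides $F(f)$. Then,
\[
  [C,D]=(-1)^{\deg D}\,\big[\,C\times D^{-1}\C[t]/\C[t]\,\big]
\]
is a cycle in $\{W=0\}$. If $\varphi$ is the value of $F(f)/D$ at $t=0$, we have
in homology
\begin{equation}\label{eqn:raise}
  [C,D]=[\dv\varphi,\,tD]\,.
\end{equation}
Indeed, on $C\times(tD)^{-1}\C[t]/\C[t]$, the function $W$ is the product of
$\varphi$ and $(tDP)(0)$, and the divisor of $W$ bounds the chain where $W$ is
real and non-negative. If $\varphi$ vanishes on $C$, then \eqref{eqn:raise}
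holds with $\dv\varphi$ read as $[C]$ times the weight of $\varphi$.

\begin{prop}\label{prop:A}
  We have $A=\cD\one\oplus(\cO\otimes V)$ as a $\cD$-module, and
  $\cD\one=\cD/\cD\mL$. Both summands are torsion free over $R[z]$. The class
  $[C,t^M]$ lies in $\cD\one$ for every $T$-invariant variety $C$.
\end{prop}
\begin{proof}
  Let $Z_L$ be the variety of $f$ modulo $t^L$ with $F(f)\equiv0$. Outside
  $Z_L$, the fibers of $(f,P)\mapsto f$ are closed half-spaces and have no
  Borel-Moore homology. Hence $H^T_*(\cH(t^L))=H^T_*(Z_L)$.

  The restriction from $Z_1=\wh X$ to $\wh X\smallsetminus0$ is bijective in
  real codimension at most $2r$. Each $\eta\in V$ therefore defines a class
  $\eta\in A$, and $h\eta=0$.

  Take $L=eb$. For $0\leq j<b$, the stratum $\ord_tf=j$ of $Z_L$ is an iterated
  affine bundle over $\wh X\smallsetminus0$. Its homology is $H^*(X)[z]$, with
  $h=\mH+jz$. The remaining closed stratum is the linear space $\ord_tf\geq b$,
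  with homology $R[h,z]\,q^b\one$. The boundary maps vanish, because $h-jz$ is
  nilpotent on the homology of the stratum $j$ and, by descending induction,
  injective on the homology of the union of the later strata. The classes
  $q^j\one$ and $q^j\eta$ are supported on $\ord_tf\geq j$. By
  \eqref{eqn:raise}, they restrict to $1$ and $\eta$ on the stratum $j$. So
  $\one$ and $V$ generate $A$, and $\cO\otimes V\to A$ is injective.

  Pushing forward to the ambient vector space and dividing by the class of
  $\{P=0\}$ defines an $R[h,z]$-linear map $A\to\Q(h,z)$ with
  \[
    q^j\one\ \mapsto\ (h)_j^{r+2}\big/(eh)_{ej}\,.
  \]
  The class $\mL\one\in H^T_*(Z_e)$ maps to zero. It is supported on the closed
  stratum, where the map is injective, so $\mL\one=0$. Conversely, suppose
  $\sum_{j\leq b}c_j(h,z)\,q^j\one$ maps to zero, with $b\geq1$. Only the last
  term can have poles at $eh=lz$ for $e(b-1)<l<eb$. Thus $c_b$ is divisible by
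  these $e-1$ linear forms, and subtracting a multiple of $q^{b-1}\mL$ lowers
  $b$. We conclude that $\cD\one=\cD/\cD\mL$ embeds in $\Q(h,z)$. Since
  $\cO\otimes V$ is a torsion $R[h,z]$-module, the sum is direct.

  By \eqref{eqn:raise}, the classes $[C,t^M]$ and $q^j\one$ are algebraic in
  $H^T_*(Z_{eb})$ for large $b$. The quotient of $H^T_*(Z_{eb})$ by the
  $R[h,z]$-span of the $q^j\one$ is torsion free. As a mixed Hodge structure, it
  is an iterated extension of Tate twists of $V$, so it has no non-zero Hodge
  classes. The last claim follows.
\end{proof}


\section{Incidence conditions}\label{sec:incidence}

\subsection{Generating series}

A \emph{cylinder} in a space of formal arcs will mean the inverse image of an
irreducible closed subvariety of a jet space. Codimensions, divisors, and Chow
groups are computed in jet spaces of sufficiently high order.

\begin{defn}
  A \textbf{condition} is a pair $v=(C_v,M_v)$, where
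  $C_v\subset\C[[t]]^{r+2}$ is a cylinder invariant under rotation and under
  multiplication by $\C[[t]]^\times$, and the \textbf{level} $M_v\geq1$ is an
  integer such that $t^{M_v}$ divides $F(f)$ on $C_v$. A \textbf{condition with
  parameter} is defined in the same way with $C_v\subset X\times\C[[t]]^{r+2}$.
  A condition is \textbf{regular} if $f(0)\neq0$ at the generic point.
\end{defn}

Introduce a variable $y_v$ for every condition $v$ without parameter, and write
$\partial_v=\partial/\partial y_v$. Power series in $y$ are arbitrary formal
sums of monomials $y^k$. For a multi-index $k$, let $B_k$ be the affine space of
tuples $(D_v)$ of monic polynomials with $\deg D_v=k_v$.

Let $C_k$ be the closure of the set of $((D_v),f)$ such that $\prod D_v$ has
distinct roots and $f(\tau+t)\in C_v$ for each root $\tau$ of $D_v$. For a
condition $u$, with or without parameter, define $C_k(u)$ by requiring also,
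before taking the closure, that the roots are non-zero and that $f$ satisfies
$u$ at $t=0$. Here, $f$ is taken modulo a high power of $\prod D_v$ or of
$t\prod D_v$. We use the same symbols for the cycles
\[
  \Big[C_k\,,\ \prod D_v^{M_v}\Big]\ \ \ \ \text{and}\ \ \ \
  \Big[C_k(u)\,,\ t^{M_u}\prod D_v^{M_v}\Big]
\]
in the family of spaces $\cH$ over $B_k$.

After tensoring with $\Q[z^{\pm1}]$, the inclusion of the fiber over $0\in B_k$
is an isomorphism on $H^T_*$. We denote the inverse by $\int$. It commutes with
push-forward along finite maps of bases. On algebraic cycles, it equals the
refined restriction to the central fiber divided by the Euler class
$k!\,z^{|k|}$ of $B_k$. Define
\[
  \mI=\sum_k y^k\int C_k\,,\ \ \ \ \ \ \br u=\sum_k y^k\int C_k(u)\,.
\]
The coefficients lie in $A_\Q[z^{-1}]$, or in $H^*(X)\otimes A_\Q[z^{-1}]$ if
$u$ has a parameter. We extend $\br{-}$ linearly to cycles. Two identities will
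be used often:
\begin{equation}\label{eqn:basic}
  \br v=z\partial_v\mI\,,\ \ \ \ \ \ \br{(tC_u,M_u+e)}=q\br u\,.
\end{equation}
For the first, label a root $\tau$ of $D_v$, intersect with the divisor $\tau=0$
of weight $z$, and use translation invariance. The second holds because $t$ is a
unit at the non-zero roots.

\begin{thm}\label{thm:flat}
  There is a series $\gamma\in\Q[q,z^{\pm1}][[y]]$, with constant term $1$ and
  \[
    \omega_v=z\partial_v\gamma/\gamma\ \in\cO[[y]]\,,
  \]
  an $\cO[[y]]$-module $\cN$ containing $\mI$ and stable under all
  $z\partial_v$, and an $\cO[[y]]$-linear map\footnote{Both $\cN$ and $\epsilon$
  are compatible with infinite sums $\sum_k y^ka_k$.}
  $\epsilon:\cN\to\F_p[q,z][[y]]$ with the following properties.\smallskip

  \noindent{\rm(a)} $\epsilon(\mI)=1$ and
  $\epsilon(z\partial_va)=(z\partial_v+\omega_v)\,\epsilon(a)$. In particular,
  $\epsilon\br v\equiv\omega_v$ modulo $p$.\smallskip

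  \noindent{\rm(b)} If $v$ is regular and the points $[f(0)]$ for $f\in C_v$ are
  not dense in $X$, then $\epsilon\br v$ vanishes at $q=y=0$.\smallskip

  \noindent{\rm(c)}
  $\epsilon\big((z\partial_v)^p\,\mI\big)=\big(\epsilon\br v|_{z=0}\big)^p$.
  \smallskip

  \noindent{\rm(d)} If $u$ has a parameter, the component of $\br u$ in
  $V\otimes(\cO\otimes V)$ lies in $\gamma\cdot V\otimes V\otimes\cO[[y]]$.
\end{thm}

The proof occupies the rest of Section~\ref{sec:incidence}.

\subsection{Reduction to linear conditions}

We allow auxiliary scalar polynomials $\phi_\alpha(t)$ of weights
$\chi_\alpha\in\{h,z\}$, truncated in the same way as $f$. They do not enter
$W$. Adding them is a further kind of stabilization and does not change
homology.

A \emph{linear condition} $\rho$ consists of a multi-index $\nu_\rho\neq0$, a
coefficient $c_\rho\in R$, an integer $b_\rho\geq0$, and a finite set $I_\rho$
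of auxiliary variables. Consider a collection of linear conditions with disjoint
sets $I_\rho$ and with finitely many members for each value of $\nu_\rho$. Put
$x_\rho=c_\rho y^{\nu_\rho}$ and
\begin{equation}\label{eqn:G}
  \mG=\sum_{m=(m_\rho)}\ \prod_\rho\Bigg(\frac{x_\rho^{m_\rho}}
  {m_\rho!\,z^{m_\rho}}\prod_{\alpha\in I_\rho}(\chi_\alpha)_{m_\rho}\Bigg)\,
  q^{\sum b_\rho m_\rho}\ \in\cD_\Q[z^{-1}][[y]]\,.
\end{equation}

\begin{prop}\label{prop:linear}
  The collection can be chosen so that $\mI=\mG\one$. Moreover, for every
  condition $u$ with parameter, $\br u$ is a sum of terms
  \[
    y^k\,\sigma\otimes c(h,z)\,\mG\,q^b\eta\,,
  \]
  finitely many for each $k$, where $\sigma\in H^*(X)$, $c\in R[h,z]$, and
  $\eta\in\{\one\}\cup V$.
\end{prop}
\begin{proof}
  We first realize $\mG\one$ by cycles. Over the space $B_m$ of tuples
  $(D_\rho)$, let $Q=\prod D_\rho^{b_\rho}$ and
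  \[
    \Lambda_m=\big[\{\,Q\text{ divides }f\,,\ D_\rho\text{ divides }
    \phi_\alpha\text{ for }\alpha\in I_\rho\,\}\,,\ Q^e\,\big]\,.
  \]
  If $\sum m_\rho\nu_\rho=k$, the formula
  $D_v=\prod_\rho D_\rho^{\nu_{\rho,v}}$ defines a finite map $B_m\to B_k$. Let
  $C'_k$ be the sum of the push-forwards of the cycles
  $\prod c_\rho^{m_\rho}\cdot\Lambda_m$. Each $\Lambda_m$ is a vector bundle over
  $B_m$. Restricting to the central fibers, we find
  $\sum y^k\int C'_k=\mG\one$.

  The systems $(C_k)$ and $(C'_k)$ are invariant under translation of $t$ and
  are \emph{factorizable}: over the open set of $B_{k'}\times B_{k''}$ where the
  two sets of roots are disjoint, the cycle of index $k'+k''$ pulls back to the
  product of the cycles of indices $k'$ and $k''$. Products make sense because
  $W$ is additive under the Chinese remainder isomorphism. We will choose the
  linear conditions so that the two systems are homotopic.

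  All chains below are locally finite and semi-algebraic, have coefficients in
  $R$, and are invariant under the compact torus in $T$. After adding auxiliary
  variables, the compact torus acts freely outside a closed set of arbitrarily
  high codimension. An invariant cycle therefore has a class in $H^T_*$, and the
  class vanishes if and only if the cycle bounds an invariant chain after
  stabilization.

  A \emph{homotopy} between $d$-cycles $C$ and $C'$ is a $(d+1)$-chain $\beta$
  in $\cH\times[0,1]$ with
  \[
    \partial\beta=C'\times1-C\times0
  \]
  whose support meets every time slice in dimension at most $d$. By
  semi-algebraic triviality, such a chain is a family of cycles which is
  locally trivial away from finitely many times. At these times, the limits from
  the left and from the right agree. Since limits commute with products, the
  product of two homotopies, taken time by time, is a homotopy.

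  We construct factorizable, translation invariant homotopies $\beta_k$ from
  $C_k$ to $C'_k$ by induction on $|k|$. The conditions with $\nu_\rho=k$ are
  chosen at step $k$. Let $\Delta\cong\bA^1\subset B_k$ be the locus where all
  roots coincide. Outside $\Delta$, factorization prescribes $\beta_k$ locally,
  and the prescriptions agree because the earlier homotopies are factorizable.
  Let $\beta^\circ$ be the closure of the resulting chain. Let $C^\circ$ be the
  part of $C'_k$ with $|m|\geq2$, which involves only earlier choices. Then,
  \[
    \partial\beta^\circ=C^\circ\times1-C_k\times0+\Omega\,,
  \]
  where $\Omega$ is a cycle supported over $\Delta$. By translation invariance,
  $\Omega$ is the product of $\Delta$ and a cycle in $\cH(t^L)\times[0,1]$. The
  latter has an integral class $w\in A$, and
  \[
    w/z=\int C_k-\int C^\circ\,.
  \]
  By Proposition~\ref{prop:A}, the right side has no component in
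  $\cO\otimes V$. Hence $w\in\cD\one$ is a finite sum of terms
  $c\,h^iz^jq^b\one$ with $c\in R$. For each term, introduce a linear condition
  with $(\nu_\rho,c_\rho,b_\rho)=(k,c,b)$, with $i$ new variables of weight $h$
  and $j$ new variables of weight $z$. After stabilization,
  \[
    \Omega=(C'_k-C^\circ)\times1+\partial\Xi
  \]
  for a translation invariant chain $\Xi$ supported over $\Delta$.

  The chain $\Xi$ may have components inside finitely many time slices. Choose a
  time $s_0\in(0,1)$ different from these. Choose an invariant continuous
  semi-algebraic function $\delta$, with values in $[0,1]$, which vanishes
  exactly on the support of $\partial\Xi$. Let $\phi$ be the value of a new
  auxiliary variable at the common root. Replace the time $s$ on $\Xi$ by
  \[
    s+(s_0-s)\,\delta\,\frac{|\phi|^2}{1+|\phi|^2}\,.
  \]
  The boundary is unchanged, and no component now lies in a slice. Then
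  $\beta_k=\beta^\circ-\Xi$ completes the induction, and $\mI=\mG\one$.

  For $\br u$, keep the homotopies $\beta_k$ and repeat the induction for the
  cycles $C_k(u)$, starting with $k=0$. They factor as
  $C_{k'}(u)\times C_{k''}$ when the second set of roots avoids the first and
  avoids $0$. The role of $\Delta$ is played by the origin of $B_k$, and the
  class $w$ lies in $H^*(X)\otimes A$. By Proposition~\ref{prop:A}, $w$ is a sum
  of terms $\sigma\otimes h^iz^jq^b\eta$. Represent $\sigma$ by a cycle in $X$,
  and $h^iz^j$ by the vanishing of new auxiliary variables at $0$. If
  $\eta=\one$, replace $Q$ by $t^bQ$ in the definition of $\Lambda_m$. If
  $\eta\in V$, require also that the value of $f/(t^bQ)$ at $0$ lies in the
  complex cone over a cycle representing $\eta$, and use the denominator
  $t(t^bQ)^e$. We obtain a factorizable system with series
  $y^k\sigma\otimes h^iz^j\,\mG\,q^b\eta$, and the induction continues as
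  before.
\end{proof}

\subsection{The operator $\mG$}

In the next two Lemmas, the $x_\rho$ are independent variables, and
$\theta_\rho=zx_\rho\,\partial/\partial x_\rho$. It suffices to prove the
Lemmas for finitely many $\rho$. We allow
\[
  \chi_\alpha=\zeta_\alpha+\kappa_\alpha h\,,\ \ \ \ \kappa_\alpha\in\{0,1\}\,,
\]
with indeterminates $\zeta_\alpha$ adjoined to $R$. Series \eqref{eqn:G} is
recovered by setting each $\zeta_\alpha$ equal to $0$ or $z$. Let
$\gamma=\mG\cdot1$, where $1\in\cO$.

\begin{lemma}\label{lemma:bimodule}
  We have $\cD[[x]]\,\mG=\mG\,\cD[[x]]$. This bimodule $\cB$ is stable under
  $z\,\partial/\partial x_\rho$, and $\cB\cdot1=\cO[[x]]\,\gamma$.
\end{lemma}
\begin{proof}
  Let $\mG_o$ be obtained by replacing $\chi_\alpha$ with
  $\chi^o_\alpha=\chi_\alpha+o_\alpha z$, for $o_\alpha\in\Z$. Define $\cB$ to be
  the $x$-adically completed span of the series $c(z,h,\theta)\,\mG_o\,q^b$,
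  where $c$ is a polynomial. We have
  \[
    \mG_o\,h=\Big(h-\sum b_\rho\theta_\rho\Big)\mG_o\,,\ \ \ \
    q\,\mG_o=\mG_{o-\kappa}\,q\,,\ \ \ \
    z\frac{\partial\mG_o}{\partial x_\rho}=
    \prod_{\alpha\in I_\rho}(\chi^o_\alpha-\theta_\rho)\,\mG_o\,q^{b_\rho}\,.
  \]
  So $\cB$ is a bimodule, is stable under $z\,\partial/\partial x_\rho$, and
  satisfies $\theta_\rho\cB\subset x_\rho\cB$. By the identity
  $(\chi+z)_m-(\chi)_m=mz\,(\chi)_{m-1}$, raising $o_\alpha$ by $1$ for
  $\alpha\in I_\rho$ changes $\mG_o$ by
  \[
    x_\rho\prod_{\alpha'\in I_\rho\smallsetminus\alpha}
    (\chi^o_{\alpha'}-\theta_\rho)\,\mG_o\,q^{b_\rho}\ \in x_\rho\cB\,.
  \]
  Therefore $\cB=\cD\mG+(x)\cB=\mG\cD+(x)\cB$. Since
  $h\gamma=\sum b_\rho\theta_\rho\gamma$, we also have
  $\cB\cdot1=\cO\gamma+(x)\cB\cdot1$. The Lemma follows by iteration.
\end{proof}

Write $\wp(Y)=Y^p-z^{p-1}Y$. Modulo $p$, the operation $\wp$ is additive on
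commuting operators, and $(Y+jz)_p=\wp(Y)$ for every $j\in\Z$. The operator
$\wp(\theta_\rho)$ is linear over functions. It acts on the rank one module
$\cO[[x]]\gamma/p$ by a scalar $\Psi_\rho\in(x)$, the $p$-curvature.

\begin{lemma}\label{lemma:curvature}
  If each $\zeta_\alpha$ is set equal to $0$ or $z$, then $\Psi_\rho$ does not
  depend on $z$.
\end{lemma}
\begin{proof}
  Keep the $\zeta_\alpha$ indeterminate. Put
  $\chi'_\alpha=\chi_\alpha-\theta_\sigma$ for $\alpha\in I_\sigma$. Let
  $\delta_\alpha$ be $1$ for $\alpha\in I_\rho$ and $0$ otherwise. Comparing the
  coefficients of $\gamma$ whose indices $m_\rho$ differ by $p$ gives
  \[
    (\theta_\rho)_p\prod_\alpha
    (\chi'_\alpha+p\delta_\alpha z)_{p\kappa_\alpha b_\rho}\cdot\gamma\ =\
    \prod_\alpha(\chi_\alpha)_{p\kappa_\alpha b_\rho}
    \prod_{\alpha\in I_\rho}(\chi'_\alpha+pz)_p\cdot
    (x_\rho q^{b_\rho})^p\,\gamma\,.
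  \]
  Modulo $p$, the operator $\wp(\chi_\alpha)$ acts by
  $Y_\alpha=\wp(\zeta_\alpha)+\kappa_\alpha\sum_\sigma b_\sigma\Psi_\sigma$.
  Hence
  \[
    \Psi_\rho\prod_\sigma\prod_{\alpha\in I_\sigma}
    (Y_\alpha-\Psi_\sigma)^{\kappa_\alpha b_\rho}\ =\
    (x_\rho q^{b_\rho})^p\prod_\alpha Y_\alpha^{\kappa_\alpha b_\rho}
    \prod_{\alpha\in I_\rho}(Y_\alpha-\Psi_\rho)\,.
  \]
  These equations determine the coefficients of the $\Psi_\rho$ recursively, as
  Laurent polynomials in the $\wp(\zeta_\alpha)$ over $\F_p[q]$. The
  coefficients are polynomial in $\zeta$ and $z$, so no negative powers occur.
  Finally, $\wp(0)=\wp(z)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flat}}

Take $\mG$ from Proposition~\ref{prop:linear}, and substitute
$x_\rho=c_\rho y^{\nu_\rho}$. Then $\cB=\cD[[y]]\mG=\mG\cD[[y]]$ is stable under
$z\partial_v$, and $\cB\cdot1=\cO[[y]]\gamma$. In particular,
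$\omega_v\in\cO[[y]]$. Define
\[
  \cN=\cB\one\,,\ \ \ \ \ \epsilon(b\one)=(b\cdot1)/\gamma\mod p
  \ \ \ \ \text{for }b\in\cB\,.
\]
If $b=\mG b'$ annihilates $\one$, then $b'\in\cD[[y]]\mL$. By \eqref{eqn:modp},
$b\cdot1\in p\,\cO[[y]]\gamma$. So $\epsilon$ is well-defined, and (a) holds.

At $q=y=0$, the map $\epsilon$ restricts a class to the stratum $f(0)\neq0$ and
then sets $\mH=0$, which proves (b). Modulo $p$,
\[
  y_v^p(z\partial_v)^p=\wp(zy_v\partial_v)
\]
acts on $\gamma$ by $\sum_\rho\nu_{\rho,v}\Psi_\rho$. By
Lemma~\ref{lemma:curvature}, the series $(z\partial_v+\omega_v)^p\cdot1$ equals
its value at $z=0$, which proves (c). Part (d) follows from the second statement
of Proposition~\ref{prop:linear}, since $c(h,z)\,\mG\,q^b\in\cB$. \qed


\section{The support estimate}\label{sec:support}

\subsection{Boundary terms}

Let $J_LX=X(\C[t]/t^L)$, and let $J^M$ be the space of arcs in $\bP^{r+1}$ with
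contact of order at least $M$ along $X$. It is an iterated affine bundle over
$J_MX$. Regular conditions of level $M$ are the same as rotation invariant
cylinders in $J^M$ or $X\times J^M$, and their codimensions are measured there.
An invariant subvariety $u$ of $J_LX$ or $X\times J_LX$ pulls back to a regular
condition $u^M$ for every $M\geq L$.

Fix an ideal $\fb$ generated by forms of degree $a$ which do not all vanish on
$X$. Let $u(\fb)$ be the order of $\fb$ along the generic arc of $u$. Define
\[
  \ell(q^dy^k)=ad-\sum_v k_v\,v(\fb)\,.
\]
For a monomial $\mu$ in $q$ and $y$, the \emph{height} of the term $\mu\br u$ is
$\ell(\mu)+u(\fb)$. We call $\mu\br u$ a \emph{boundary term} if $\mu\neq1$ or
$u$ is not regular.

For conditions $u$ and $v$, where $v$ has no parameter, take the closure of the
family of $f$ which satisfy $u$ at $0$ and $v$ at $\tau\neq0$. Let $v*u$ be the
regular part of the divisor $\tau=0$. It is a cycle of level $M_u+M_v$.

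\begin{lemma}\label{lemma:boundary}
  The following identities hold up to integer combinations of boundary terms
  $y^k\br{u'}$ with $M_{u'}\geq M_u$, finitely many for each $k$.\smallskip

  \noindent{\rm(a)} If $u$ is regular and $\varphi$ is a rational function of
  weight $jz$ on the corresponding cylinder in $J^M$ or $X\times J^M$, then
  $\br{\dv\varphi}=jz\br u$.\smallskip

  \noindent{\rm(b)} If $u=u_0^M$, then $\br{u_0^{M+1}}=\br u$.\smallskip

  \noindent{\rm(c)} $\br{v*u}=z\partial_v\br u$.\smallskip

  \noindent The boundary terms have height at least $u(\fb)$ in {\rm(a)} and
  {\rm(b)}, and at least $u(\fb)+v(\fb)$ in {\rm(c)}.
\end{lemma}
\begin{proof}
  For (a), take the divisor of $\varphi$ on $C_k(u)$. Consider a component, and
  let $k'\leq k$ count the roots which are $0$ at its generic point. Locally
  there, $C_k(u)=C_{k'}(u)\times C_{k-k'}$, and $\varphi$ comes from the first
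  factor. The component is therefore $C_{k-k'}(u')$, where $u'$ is a component
  of $\dv\varphi$ on $C_{k'}(u)$ lying over $0\in B_{k'}$, and the multiplicity
  does not depend on $k$. The cylinder $u'$ is invariant because the groups are
  connected. It is a condition of level $M_u+\sum k'_wM_w$. Summing over $k$
  gives the term $y^{k'}\br{u'}$. On $C_{k'}(u)$, every generator of $\fb$ is
  divisible by
  \begin{equation}\label{eqn:Db}
    D_\fb=t^{u(\fb)}\prod_w D_w^{w(\fb)}\,,
  \end{equation}
  which gives the bound on the height.

  For (b), apply the same argument to the divisor in \eqref{eqn:raise}. For (c),
  add a labelled point $\tau$ with condition $v$, and apply the argument to the
  divisor of $\tau$.
\end{proof}

Suppose $M_u>eK$. By \eqref{eqn:basic}, each boundary term in
Lemma~\ref{lemma:boundary} either is $q^K$ times another term or can be
rewritten, with the same height, as
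\begin{equation}\label{eqn:normal}
  \mu\br{u''}\,,\ \ \ \ \mu=q^by^k\neq1\,,\ \ \ \ u''\text{ regular}\,,\ \ \ \
  M_{u''}\geq M_u-eb\,.
\end{equation}
Since $u''$ comes from a divisor, its codimension is determined by $\mu$ and the
codimensions of the conditions involved. It does not depend on the levels.

\subsection{Collision of $p$ points}

Fix $j\in\Z$. Let $j'=\max(0,\lceil j/p\rceil)$ and $l=\max(1,j')$. Consider the
contact loci
\[
  \Gamma=\{\ord\fb\geq j\}\subset J_{pl}X\,,\ \ \ \ \
  \Gamma'=\{\ord\fb\geq j'\}\subset J_lX\,.
\]
Over the space of monic polynomials $D$ of degree $p$, form the variety of maps
$\Spec\C[t]/D^l\to X$ along which $\fb$ is divisible by $D^{j'}$. For an
invariant subvariety $v\subset\Gamma'$, let $W_v$ be the closure of the locus
where $D$ has distinct roots and the jet at each root lies in $v$. The refined
fiber of $W_v$ over $D=t^p$ defines a class $\Theta(v)$ in the equivariant Chow
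group $CH^{\C^*}_*(\Gamma)$.

\begin{lemma}\label{lemma:span}
  The classes $\Theta(v)$ span $CH^{\C^*}_*(\Gamma)\otimes\F_p[z^{\pm1}]$ over
  $\F_p[z^{\pm1}]$.
\end{lemma}
\begin{proof}
  We reduce all Chow groups modulo $p$ and invert $z$. If the group $\mu_p$ of
  $p^{\mathrm{th}}$ roots of unity has no fixed point on a $\C^*$-variety, the
  stabilizers have order prime to $p$ and the Chow group vanishes. By excision,
  the Chow group of any $\C^*$-variety is spanned by the invariant subvarieties
  of the $\mu_p$-fixed locus.

  The fixed points of our variety of maps have $D=t^p-\sigma$ and depend only on
  $t^p-\sigma$. The fixed locus is thus $\bA^1_\sigma\times\Gamma'$. Likewise,
  the fixed locus of $\Gamma$ is $\Gamma'$. By induction on dimension, it
  suffices to show that $\Theta(v)$ is a unit times $[v]$, modulo subvarieties
  of $\Gamma'$ of smaller dimension.

  Over $\sigma\neq0$, the fiber of $W_v$ is a product of $p$ copies of $v$
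  permuted cyclically. The fixed locus over $\sigma\neq0$ is therefore
  irreducible of dimension $\dim v+1$. Let $\wt v$ be its closure. Write $[W_v]$
  as a homogeneous combination of invariant subvarieties of its fixed locus. The
  coefficient of $\wt v$ is a unit. Otherwise, the fundamental class of an
  invariant nonsingular open set meeting $\wt v$ would vanish, which is
  impossible by restriction to a $\mu_p$-fixed point.

  Now restrict to $D=t^p$. On subvarieties of $\bA^1\times\Gamma'$, refined
  restriction is $(p-1)!\,z^{p-1}$ times intersection with $\sigma=0$.
  Subvarieties contained in $\sigma=0$ contribute nothing, since $\sigma$ has
  weight $pz$. The others, apart from $\wt v$, contribute cycles of dimension
  less than $\dim v$.

  The fiber of $\wt v$ over $\sigma=1$ is obtained from $v$ by a change of local
  coordinate. The group of coordinate changes is connected and preserves
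  $\Gamma'$. So the fiber $v_0$ over $\sigma=0$ is rationally equivalent to $v$
  in $\Gamma'$. Since $\C^*$ acts on $\Gamma'$ through $\C^*/\mu_p$, the
  equivariant class $[v_0]-[v]$ is divisible by $pz$ \cite[Cor.~2.3]{Bri}.
\end{proof}

\subsection{The estimate}

Consider a rational curve of degree $d$ through a general point of $X$ which
satisfies the conditions recorded by $y^k$ and one more condition $v$. By
B\'ezout's theorem, $\ell(q^dy^k)\geq v(\fb)$. The monomials of $\epsilon\br v$
obey the same inequality.

\begin{thm}\label{thm:support}
  Let $v$ be a regular condition without parameter. If $\mu=q^dy^k$ occurs in
  $\epsilon\br v$ and $M_v>(a+e)(d+1)$, then $\ell(\mu)\geq v(\fb)$.
\end{thm}
\begin{proof}
  We use induction on the total degree of $\mu$. The case $\mu=1$ is
  Theorem~\ref{thm:flat}(b). Let $\mu\neq1$, put $j=\ell(\mu)+1$, and let
  $M>(a+e)(d+1)$. Note that $M\geq j$. For a regular condition $u$ of level $M$
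  with $u(\fb)\geq j$, let
  \[
    c(u)\in\F_p[z]
  \]
  be the coefficient of $\mu$ in $\epsilon\br u$. We must show that $c=0$.

  By \eqref{eqn:normal} with $K=d+1$ and the induction hypothesis, boundary
  terms of height at least $j$ and level at least $M$ do not contribute to the
  coefficient of $\mu$. The equivariant Chow group of a $\C^*$-variety is
  generated over $\Z[z]$ by invariant subvarieties, and the relations are those
  given by divisors of eigenfunctions \cite[Thm.~2.1]{Bri}. By
  Lemma~\ref{lemma:boundary}(a), $c$ is a $\Z[z]$-linear map on the Chow group
  of $\{\ord\fb\geq j\}\subset J^M$. The latter group is $CH^{\C^*}_*(\Gamma)$
  by homotopy invariance. By Lemma~\ref{lemma:boundary}(b), the map does not
  depend on $M$.

  Let $v\subset\Gamma'$ be an invariant subvariety, viewed as a condition of
  level $M$. Starting from $z\partial_v\mI=\br v$ and applying
  Lemma~\ref{lemma:boundary}(c) repeatedly, we write $(z\partial_v)^p\mI$ as a
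  $\Z[z]$-combination of terms of height at least $p\,v(\fb)\geq j$. The terms
  which are not boundary terms form a cycle of level $pM$. Its class is
  $\Theta(v)$. Indeed, each coefficient of Lemma~\ref{lemma:boundary}(c) comes
  from an equality of cycles. After multiplication by $k!\,z^{|k|}$, it is an
  equality of refined central fibers in the Chow group of the contact locus.
  Together, these equalities compute the refined central fiber for $p$ points
  with condition $v$.

  By Theorem~\ref{thm:flat}(c), $c(\Theta(v))$ is the coefficient of $\mu$ in
  $(\epsilon\br v|_{z=0})^p$. If it is non-zero, then $\mu=\mu_1^p$ for a
  monomial $\mu_1$ of $\epsilon\br v$. By induction,
  \[
    \ell(\mu)=p\,\ell(\mu_1)\geq p\,v(\fb)\geq j\,,
  \]
  a contradiction. So $c(\Theta(v))=0$ for all $v$, and Lemma~\ref{lemma:span}
  gives $c=0$.
\end{proof}


\section{Birational maps}\label{sec:birational}

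\subsection{Notation}

Let $\Phi:X\dashrightarrow Y$ be a birational map to a nonsingular projective
variety. Since $\operatorname{Pic}X=\Z\mH$, the map $\Phi$ is given by forms
$s_0,\dots,s_m$ with no common divisor on $X$. Let the form $s_*$ cut out the
union of the divisors contracted by $\Phi$. From now on,
\[
  \fb=(s_*s_0,\dots,s_*s_m)\,.
\]
Let $w_1,\dots,w_c\subset Y$ be the prime divisors contracted by $\Phi^{-1}$,
with local equations $\sigma_i$. There is a $\C^*$-torsor $\wh Y\to Y$ on which
$\Phi^{-1}$ lifts to an equivariant morphism
\[
  \psi:\wh Y\to\wh X
\]
not vanishing along any divisor. The ideal $\psi^*\fb$ is generated by
$\prod\sigma_i^{n_i}$ for some $n_i>0$, and $\psi$ is an isomorphism over the
complement of the zero locus of $\fb$.

The blow-up of an ideal $\fa$ induces an isomorphism of arc spaces over each
locus where $\fa$ has a fixed finite order. Using a common resolution, we
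identify cylinders in $X\times J_\infty X$ birationally with cylinders in
$X\times J_\infty Y$, and likewise without the first factor; see \cite{ELM}. We
also write $w_i$ for the cylinder of arcs starting on $w_i$. For a cylinder $u$,
let $b(u)$ and $k_i(u)$ be the generic orders of $\psi$ and $\sigma_i$.

Let $N$ be a large integer. We set all variables $y_v$ to zero except for the
variables $y_i$ of the conditions $w_i^N$. Let
\[
  S=\F_p[[q,y_1,\dots,y_c]]\,,
\]
with maximal ideal $\fm$. Define $\nu(u)=q^{b(u)}\prod y_i^{k_i(u)}$. The
formula for $\psi^*\fb$ gives $w_i(\fb)=n_i$ and
\begin{equation}\label{eqn:nu}
  \ell(\nu(u))=-u(\fb)\,.
\end{equation}

Identify $V\otimes V$ with $\End(V)$. For a condition $u$ with parameter, let
\[
  \lambda(u)\in\End(V)\otimes S
\]
be obtained from the component of $\br u$ in Theorem~\ref{thm:flat}(d) by
dividing by $\gamma$ and reducing modulo $(p,z)$. The identities of
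Lemma~\ref{lemma:boundary} become
\begin{equation}\label{eqn:lambda}
  \lambda(\dv\varphi)=0\,,\ \ \ \ \ \lambda(u^{M+1})=\lambda(u^M)\,,\ \ \ \ \
  \lambda(v*u)=\epsilon\br v|_{z=0}\cdot\lambda(u)\,,
\end{equation}
up to boundary terms. For the last, we differentiate before setting variables to
zero.

\subsection{Cycles in general position}

Let $u\subset J_\infty X$ be an invariant cylinder, and let $\pi$ be a flat
invariant map from a dense invariant open subset of $u$ to a nonsingular
projective variety $E$. For a cycle $Z$ on $X\times E$, let $\pi^*Z$ be the
closure of the flat pull-back. It is a combination of cylinders in
$X\times J_\infty X$.

\begin{lemma}\label{lemma:moving}
  For each large $N$, there is a linear map
  $\Pi:H^*(E,\Q)\to A_\Q[z^{-1}][[y]]$. Every cycle $Z$ on $X\times E$ is
  rationally equivalent to a cycle $Z'$, independent of $N$, whose components
  meet $X\times\operatorname{im}\pi$ and which satisfies
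  \[
    \br{(\pi^*Z')^N}=(1\otimes\Pi)[Z]\,.
  \]
\end{lemma}
\begin{proof}
  Let $G_k$ be the closure of the graph of $\pi:C_k(u^N)\dashrightarrow E$. It
  is proper over $C_k(u^N)$. Put
  $\Pi(\eta)=\sum_ky^k\int\pi^*\eta\cap[G_k]$. Let $G_k^\circ\subset G_k$ be the
  open set where the roots are distinct and non-zero and the arc at $0$ lies in
  the given open subset of $u$. It is flat over $E$. Stratify $E$ by the
  dimension of the fibers of $G_k\smallsetminus G_k^\circ\to E$.

  By Chow's moving lemma \cite{Rob}, we may take $Z'$ to meet properly the
  products of $X$ with all these strata and with the complement of
  $\operatorname{im}\pi$. The choices in the proof of the moving lemma need only
  be general, so the countably many pairs $(k,N)$ can be treated at once. The
  inverse image of $Z'$ in $X\times G_k$ has the expected dimension and no
  component outside $X\times G_k^\circ$. It represents $\pi^*[Z]\cap[X\times
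  G_k]$ and pushes forward to $C_k((\pi^*Z')^N)$.
\end{proof}

\subsection{Finite generation}

The next result is the only place where Theorem~\ref{thm:support} is used.

\begin{prop}\label{prop:finite}
  There are invariant cylinders $u_1,\dots,u_n\subset X\times J_\infty X$ with
  the following property. Given $K$ and $c_0$, there is an $N_0$ such that, for
  $N\geq N_0$ and every regular condition $u$ with parameter of codimension at
  most $c_0$ and level at least $N_0$,
  \[
    \lambda(u)\equiv\sum_{j=1}^n a_j\,\lambda(u_j^N)\mod\fm^K\,,
  \]
  where each monomial $\mu$ of $a_j\in S$ satisfies
  $\ell(\mu)+u_j(\fb)\geq u(\fb)$.
\end{prop}
\begin{proof}
  Let $\wt X\to X$ be a log resolution of $\fb$, obtained by blowing up an ideal
  $\fa$ whose zero locus lies in that of $\fb$. Let $E_i$ be the components of
  the divisor of $\fb$ on $\wt X$. The \emph{depth} of an arc is the order of
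  $\fa\fb$. For $\bm=(m_i)$, let $\Sigma_\bm\subset J_\infty X$ be the set of
  arcs whose lift has contact of order exactly $m_i$ with each $E_i$. It is open
  and closed in a locus of constant depth, so its frontier has greater depth.

  Let $E_\bm$ be the intersection of the $E_i$ with $m_i>0$. The map
  $\pi:\Sigma_\bm\to E_\bm$ is an iterated affine bundle over a torus bundle
  over an open subset. Every cycle on $X\times\Sigma_\bm$ is therefore
  rationally equivalent to the pull-back of a cycle $Z$ on $X\times E_\bm$. We
  write $(\bm,Z)$ for $\pi^*Z$. The codimension of the locus of depth at least
  $j$ tends to infinity with $j$ \cite{ELM}. In bounded codimension, only
  finitely many $\Sigma_\bm$ occur, and they are defined by jets of bounded
  order.

  For each $\bm$ with all $m_i\leq1$, choose finitely many subvarieties $Z_j$
  which generate the image of the integral Chow group in
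  $H^*(X\times E_\bm,\Q)$. Let the $u_j$ be the non-empty cylinders among the
  $(\bm,Z_j)$.

  We use induction on $K$, then on the codimension of $u$, then descending
  induction on the depth of $u$. Boundary terms of height at least $u(\fb)$ can
  be ignored by \eqref{eqn:normal} and the induction on $K$. Conditions $u'$ of
  the same codimension as $u$ and of greater depth, with $u'(\fb)\geq u(\fb)$,
  can also be ignored.

  Suppose the generic point of $u$ lies over $\Sigma_\bm$. Rational equivalences
  between invariant cycles are generated by divisors of eigenfunctions on
  invariant subvarieties \cite[Thm.~2.1, Cor.~2.3]{Bri}. By the first two
  identities of \eqref{eqn:lambda}, we may move $u$ by rational equivalence over
  $X\times\Sigma_\bm$ and then change the level. So we may assume that
  $u=(\bm,Z)^N$.

  Suppose $m_i\geq2$ for some $i$. Let $\bm'$ be obtained by lowering $m_i$ by
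  $1$, and let $v$ be the cylinder of arcs starting on $E_i$. We claim that
  $v*(\bm',Z)$ equals $(\bm,Z)$ plus components of greater depth. Near a point
  of $\tau=0$ with the same depth as $\Sigma_\bm$, the ideals $\fa$ and $\fb$
  pull back to monomials in $t$ and $t-\tau$, so the family of formal arcs lifts
  to $\wt X$. There, it consists of the arcs which start on $Z$ and along which
  $E_i$ has divisor $t^{m_i-1}(t-\tau)$ and every other $E_j$ has divisor
  $t^{m_j}$. This family is smooth over $\bA^1_\tau\times Z$, which proves the
  claim. We may thus replace $\lambda(u)$ by
  \[
    \epsilon\br{v^N}|_{z=0}\cdot\lambda\big((\bm',Z)^N\big)\,.
  \]
  By Theorem~\ref{thm:support}, the monomials of the first factor satisfy
  $\ell\geq v(\fb)$ modulo $\fm^K$. The cylinder $(\bm',Z)$ has smaller
  codimension, and the order of $\fb$ on it is $u(\fb)-v(\fb)$. The induction
  hypothesis applies.

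  Suppose all $m_i\leq1$. Subtracting a combination of the $Z_j$, we may assume
  that $Z$ has class zero in rational cohomology. By Lemma~\ref{lemma:moving},
  applied to each component of $E_\bm$, we can move $Z$ to a cycle $Z'$ with
  $\br{(\bm,Z')^N}=0$.
\end{proof}

\subsection{Relations from $Y$}

The terms of least height in Lemma~\ref{lemma:boundary}(a) are exactly those
which are visible on the arc space of $Y$.

\begin{lemma}\label{lemma:Y}
  Let $u\subset X\times J_\infty Y$ be an invariant cylinder, and let $\varphi$
  be a rational eigenfunction on $u$ with divisor $\sum n_{u'}\,u'$, computed in
  $X\times J_\infty Y$. Fix $K$. For large $N$, the sum
  \[
    \sum n_{u'}\,\nu(u')\,\lambda(u'^N)
  \]
  is congruent modulo $\fm^K$ to a combination of terms $\mu\,\lambda(u'')$ of
  positive height, with $u''$ regular. The codimension of $u''$ and the
  difference $N-M_{u''}$ are bounded above independently of $N$.
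\end{lemma}
\begin{proof}
  We study Lemma~\ref{lemma:boundary}(a) and (b) for $u^M$, with $M$ and $N$
  large. Let $D_\fb$ be as in \eqref{eqn:Db}, and let $D_F=t^M\prod D_i^N$. We
  take $f$ with entries in the completion $\wh\cO$ of $\cO_{B_k}[t]$ along
  $t\prod D_i$. Passing to this limit of affine bundles does not change orders
  of vanishing. The terms of height exactly $u(\fb)$ come from the divisors of
  $C_k(u^M)$ which meet the open set where
  \begin{equation}\label{eqn:open}
    s(f)\in D_\fb\cdot\wh\cO^\times
  \end{equation}
  for one of the generators $s=s_*s_j$ of $\fb$. We describe this open set near
  the central fiber.

  \smallskip
  \noindent\emph{Step 1: exact solutions.} Since $X$ is nonsingular, we can
  write $s^\kappa=\sum\xi_i\,\partial_iF$ for a vector $\xi$ of polynomials. For
  $f$ satisfying \eqref{eqn:open} and $F(f)\in D_F\wh\cO$, put
  \[
    \wt f=f-\eta\,(D_F/D_\fb^\kappa)\,\xi(f)\,,\ \ \ \ \eta\in\wh\cO\,.
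  \]
  The equation $F(\wt f)=0$ takes the form
  \[
    F(f)/D_F=\eta\cdot\big(s(f)/D_\fb\big)^\kappa+
    \eta^2\,(D_F/D_\fb^{2\kappa})\cdot(\cdots)\,.
  \]
  It has a unique solution by Hensel's lemma, and $F(f)/D_F$ is $\eta$ times a
  unit. Conversely, $f$ is recovered from $(\wt f,\eta)$ by successive
  approximation. For large $M$ and $N$, the arcs $f$ and $\wt f$ agree to the
  order needed to define $u$, $\varphi$, the $u'$, and the $w_i$. So the open
  set \eqref{eqn:open} in $C_k(u^M)$ is the product of the space of all $\eta$
  and the analogous closure $\wt C$ formed with $\wt f\in\wh X(\wh\cO)$.

  \smallskip
  \noindent\emph{Step 2: arcs in $Y$.} Let $\cY$ be the space of
  $(x,(D_i),g)$, with $g\in\wh Y(\wh\cO)$, such that $x$ and the arc of $g$ at
  $0$ define a point of $u$, and
  \[
    \sigma_i(g)\in t^{k_i(u)}D_i\cdot\wh\cO^\times\,.
  \]
  By Weierstrass preparation, these equations determine the $D_i$. Since $Y$ is
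  nonsingular, the truncations of $\cY$ are smooth over those of $u$ near the
  central fiber. The central fiber is the inverse image of the locus in $u$
  where each $\sigma_i$ has order exactly $k_i(u)+k_i$. The locus of distinct
  non-zero roots is dense, since $g$ can be made transverse to $\sum w_i$ away
  from $0$ without changing a given jet at $0$.

  The formula $\wt f=t^{-b(u)}\psi(g)$ gives a birational morphism from the open
  set \eqref{eqn:open} in $\cY$ to $\wt C$. We show that the inverse is regular
  at every point of the central fiber. Call a rational function on $\wh X$
  \emph{exact} if, near the point, its value on $\wt f$ is a Laurent monomial in
  $t$ and the $D_i$ times a unit. The value of a regular function is always
  divisible by the monomial given by its generic orders. Hence two regular
  functions are exact if their product is.

  By \eqref{eqn:open}, $s_*$ and $s_j$ are exact, and the ratios $s_i/s_j$
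  define a point $\bar g\in Y(\wh\cO)$. Choose a form $G$, non-zero at
  $\bar g(0)$, such that $\wh Y$ is trivial and the $w_i$ are principal over
  $\{G\neq0\}$. Then $s_*\,G(s_0,\dots,s_m)$ is exact, and so is every unit on
  the open set of $\wh X$ where it does not vanish. The functions $\sigma_i$ and
  the fiber coordinate of $\wh Y$ are such units, and their monomials can be
  read off at the generic point. So $\bar g$ lifts to a point of $\cY$, which
  gives the inverse.

  \smallskip
  \noindent\emph{Step 3: the divisors.} By Steps 1 and 2, the terms of height
  $u(\fb)$ in Lemma~\ref{lemma:boundary}(a) correspond to the prime divisors
  $u'\subset u$ in $X\times J_\infty Y$. The divisor $u'$ occurs for
  $k_i=k_i(u')-k_i(u)$, with multiplicity $n_{u'}$. Along it, $f$ vanishes to
  order $b=b(u')-b(u)$. The resulting term is
  \[
    n_{u'}\,\frac{\nu(u')}{\nu(u)}\,\br{u'^{\,M+N|k|-eb}}\,.
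  \]
  In Lemma~\ref{lemma:boundary}(b), the divisor on the open set \eqref{eqn:open}
  is $\eta(0)=0$. It has no component in the central fiber if $k\neq0$, and it
  is $u^{M+1}$ if $k=0$. So all boundary terms in (b) have height greater than
  $u(\fb)$.

  Take $M=N$ and multiply relation (a) by $\nu(u)$. Use (b), for the cylinders
  $u'$, to return all their levels to $N$. The Lemma follows from
  \eqref{eqn:nu} and \eqref{eqn:normal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $u_1,\dots,u_n$ from Proposition~\ref{prop:finite}. By enlarging the list,
we may assume that $u_1$ is the cylinder of pairs $(x,f)$ with $[f(0)]=x$. The
diagonal acts as the identity, so $\lambda(u_1^N)$ is invertible modulo $\fm$.
Let $K$ be greater than the total degree of the monomial
\[
  \nu=\nu(u_1)\cdots\nu(u_n)\,.
\]

The jet spaces of $Y$ are iterated affine bundles over $Y$. In
$X\times J_\infty Y$, each $u_i$ is therefore rationally equivalent to the
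pull-back $\pi^*Z_i$ of a cycle $Z_i$ on $X\times Y$. We choose $Z_i$ as in
Lemma~\ref{lemma:moving}, where $\pi(f)=\Phi(f(0))$ on the open set of arcs
which start outside the zero locus of $\fb$. The components $u$ of $\pi^*Z_i$
then have $\nu(u)=1$. We realize the rational equivalences by finitely many
eigenfunctions on invariant cylinders. None of these choices depends on $N$.

Now take $N$ large. Apply Lemma~\ref{lemma:Y} to the eigenfunctions and
Proposition~\ref{prop:finite} to the resulting terms of positive height. We
obtain
\[
  \sum_{j=1}^n B_{ij}\,\lambda(u_j^N)\ \equiv\
  \lambda\big((\pi^*Z_i)^N\big)\mod\fm^K\,,
\]
for polynomials $B_{ij}\in S$. By \eqref{eqn:nu}, every monomial $\mu$ of
$B_{ij}-\delta_{ij}\,\nu(u_j)$ satisfies $\ell(\mu)>\ell(\nu(u_j))$. Hence $\nu$
occurs in $\det B$ with coefficient $1$, and $\det B\notin\fm^K$. By Cramer's
rule, there are polynomials $B_i$ with
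\[
  \det(B)\,\lambda(u_1^N)\ \equiv\
  \sum_i B_i\,\lambda\big((\pi^*Z_i)^N\big)\mod\fm^K\,.
\]
The part of lowest degree on the right is a non-zero polynomial times an
invertible matrix. So the right side has non-zero determinant.

Lift the $B_i$ to polynomials over $\Z$. The component of
$\sum B_i\br{(\pi^*Z_i)^N}$ in $\End(V)$ has non-zero determinant, since the
same is true after dividing by $\gamma$ and reducing modulo $(p,z)$. By
Lemma~\ref{lemma:moving}, this endomorphism factors through
\[
  \sum_i B_i\,(Z_i)_*:V\to H^*(Y,\Q)[q,y]\,.
\]
Some maximal minor of $\sum T_i\,(Z_i)_*|_V$ is thus a non-zero polynomial in
the indeterminates $T_i$. For suitable integers $T_i$, the cycle $\sum T_iZ_i$
acts injectively on $H^r_\prim(X,\Q)$.

Compose this cycle with the algebraic projector onto primitive cohomology, and
add $\sum_j\mH^{r-j}\times\mH_Y^j$ for an ample class $\mH_Y$ on $Y$. The added
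cycle annihilates primitive classes and sends $\mH^j$ to $e\,\mH_Y^j$. Since $X$
is Hodge general, no homogeneous component of the image of a primitive class is
a non-zero Hodge class. The sum is therefore injective on $H^*(X,\Q)$. \qed

\subsection{Proofs of the Corollaries}

Corollary~\ref{cor:betti} holds because algebraic correspondences preserve the
difference $i-j$ of the Hodge type.

For Corollary~\ref{cor:invariant}, the cycle of Theorem~\ref{thm:main} must send
$H^r_\prim(X,\Q)$ into $H^r_\prim(X',\Q)$, since the remaining cohomology of
$X'$ consists of Hodge classes. By symmetry, the two spaces have the same
dimension, so the map is an isomorphism. The rank \eqref{eqn:rank} is strictly
increasing in $e$, so the degrees agree. By Griffiths' infinitesimal Torelli
theorem, the period map is injective on a small deformation space of any
hypersurface under consideration. Countably many such spaces cover the moduli
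space, and there are only countably many isomorphisms between two finite
dimensional $\Q$-vector spaces. The countability claim follows.

Corollary~\ref{cor:torelli} follows from the generic Torelli theorem with
rational coefficients \cite{Don,Voi22}: if $X$ is very general, then every
nonsingular hypersurface of the same degree and dimension whose primitive
cohomology is isomorphic to $H^r_\prim(X,\Q)$ as a Hodge structure is isomorphic
to $X$. The theorem holds for all but finitely many $(e,r)$, and for cubics of
dimension $r\geq3$ with $3\nmid r+2$. If $X'$ is birational to $X$ and has the
same degree, the injection of Theorem~\ref{thm:main} provides the required
isomorphism. \qed

\end{document}
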